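\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\Z^d}
\newcommand{\Exp}[1]{\langle#1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title{Spin-glass order for Edwards--Anderson models with power-law
couplings: The full range $0<\alpha<d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

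\begin{abstract}
Consider the Ising spin glass on $\Zd$ whose couplings are independent and
centered, with variance of order $|x-y|^{-d-\alpha}$ for some $\alpha>0$.
Kotliar, Anderson and Stein predicted in 1983 that the one-dimensional model
has a spin-glass phase when $\alpha<1$. The corresponding prediction in
dimension $d$ is for $\alpha<d$. The rigorous results so far concern the
absence of order, or order on a bounded scale.

We prove the prediction for all $d\ge1$ and $0<\alpha<d$, and for every
coupling distribution with a finite third moment: at low temperature, the
two-point function $\E[\Exp{\varphi_x\varphi_y}^2]$ on a large torus is close
to 1, uniformly in $x,y$ and in the volume. For a spread-out Gaussian model,
order occurs at any given temperature below the Sherrington--Kirkpatrick
critical temperature, once the spread-out parameter is large. The proof rests
on a positivity principle for overlaps that needs no perturbation of the
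Hamiltonian. We obtain it by iterating a recursion equation whose kernel is
the 1-step distribution of a random walk.
\end{abstract}

\tableofcontents

\section{Introduction and the main results}
\subsection{Introduction}
The mean-field theory of spin glasses is now largely rigorous. For the
Sherrington--Kirkpatrick (SK) model, the free energy is given by the Parisi
formula \cite{t06}, and the low-temperature phase is understood in detail
\cite{p13}. For the Edwards--Anderson model on $\Zd$ \cite{ea75}, the first
question is still whether an ordered phase exists at positive temperature.
Since the couplings have random signs, order is measured by the two-point
function
\begin{align}\label{eq:Gintro}
G_\beta(x,y)=\E\big[\Exp{\varphi_x\varphi_y}^2\big]=\E\Exp{q_xq_y},
\qquad q_x=\varphi^1_x\varphi^2_x,
\end{align}
where $\varphi^1,\varphi^2$ are independent samples from the Gibbs measure
$\Exp{\cdot}$ at inverse temperature $\beta$, and $\E$ is the average over
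the couplings. The question is whether $G_\beta(x,y)$ stays away from zero as
$|x-y|\to\infty$.

A standard setting for this question is the long-range model, in which the
coupling between $x$ and $y$ has variance $D(x-y)\approx|x-y|^{-d-\alpha}$.
Kotliar, Anderson and Stein \cite{kas83} predicted an ordered phase in $d=1$
for $0<\alpha<1$ (in their notation, for
$\sigma=\frac{1+\alpha}2\in(\frac12,1)$). Scaling arguments
\cite{bmy86,fh88} extend the prediction to $0<\alpha<d$, because the long
bonds between two neighboring cubes of side $r$ have total variance of order
$r^{d-\alpha}$. On the rigorous side, and under various assumptions on the
coupling distribution, the free energy exists for all $\alpha>0$ \cite{ks79},
there is no order at high temperature \cite{fz87}, and there is no order at
any temperature if $d=1$ and $\alpha>1$ \cite{coe87}. The closest result in
the direction of order is due to Franz and Toninelli \cite{ft04}. They showed
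that, in the Kac limit, the free energy and the overlaps on the scale of the
interaction range are described by the SK model. There are also free-energy
bounds for a hierarchical version \cite{cbg14}, and results on glassy
behavior of the short-range model at zero temperature \cite{c23}. To our
knowledge, long-range order at positive temperature has not been proven for
any $d$ and $\alpha>0$ when the couplings are centered.

For the ferromagnet with power-law couplings, Dyson \cite{d69} proved order
by showing that the block magnetization loses only a summable amount from one
scale to the next. His argument relies on the Griffiths inequalities, which
are not available for spin glasses. The analogue of the block magnetization
is the block overlap $R_B=|B|^{-1}\sum_{x\in B}q_x$. The two samples do not
interact, so there is no energy term that visibly prevents $R_B$ and $R_{B'}$
from having opposite signs and canceling each other.

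We show that such cancellation is nevertheless rare. Our conclusions are:
\begin{itemize}
\item
Two samples from an arbitrary measure, tilted by a strong Gaussian field,
have an almost nonnegative overlap. The error bound depends only on the
strength of the field.
\item
The long-range Edwards--Anderson model has spin-glass order at low
temperature whenever $0<\alpha<d$. This holds for Gaussian couplings and
$\pm$ couplings alike, and no spread-out parameter is needed.
\end{itemize}
The second item confirms the existence of the phase predicted in
\cite{kas83}, in the whole predicted range.

Part of the proof has a parallel in the work of Chen and Sakai \cite{cs19}
on long-range self-avoiding walk, percolation and the Ising model. They
observed that a heavy tail of $D$ forces the signed kernel in the lace
expansion to be nonnegative. The recursion equation then belongs to a genuine
random walk with a new 1-step distribution $\cD$. By iterating it, they
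transfer information from the lace-expansion coefficient $\varPi$ to the
two-point function, with no regularity estimate on the $n$-step distribution.
There is no lace expansion at low temperature, and we use none of their
estimates. We do, however, find an exact equation
\begin{align}\label{eq:recintro}
v=\varPi+\cD v
\end{align}
for the vector $v$ of bond variables between two blocks. Here $\cD$ is the
1-step distribution of a random walk on spin configurations. The heavy tail
of $D$ is again the source of positivity: it makes the Gaussian field between
the blocks strong, which forces the inner products of the values of $\varPi$
along the walk to be almost nonnegative. Iterating \eqref{eq:recintro} passes
this property on to $v$, and the inner product of $v$ for two samples is
$R_BR_{B'}$. The error is only a negative power of the logarithm of the
scale. That is enough, since for $\alpha<d$ we can move from scale $r$ to
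scale $r^{1+\kappa}$ in a single step.

We add a comment on the first item above. It is a version of Talagrand's
positivity principle \cite{t03,p13}. The known principle, like Panchenko's
synchronization of overlaps \cite{p15}, is derived from the full family of
Ghirlanda--Guerra identities. Those identities are obtained by adding
$p$-spin interactions of all orders and averaging over their strengths. Here
the estimate is needed for all pairs of blocks in one and the same two-body
model, so we cannot perturb the Hamiltonian. Resampling a small part of the
disorder is in the spirit of stochastic stability \cite{ac98}. The way we
choose how much to resample is borrowed from pinning and
stochastic-localization arguments \cite{m08,e13}.

We now define the model and state the results precisely.

\subsection{The model and the main results}
\subsubsection{The couplings}
\begin{assumption}\label{ass}
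$D$ is a probability distribution on $\Zd$ with $D(-x)=D(x)$, and there are
$\alpha,c>0$ such that
\begin{align}
c|x|^{-d-\alpha}\le D(x)\le\tfrac1c|x|^{-d-\alpha}\qquad[x\ne o].
\end{align}
The random variable $\xi$ satisfies $\E\xi=0$, $\E\xi^2=1$ and
$\E|\xi|^3<\infty$.
\end{assumption}

An example with a spread-out parameter $L\ge1$ is
\begin{align}\label{eq:eg}
D(x)=\frac{h(x/L)}{\sum_{y\in\Zd}h(y/L)},\qquad
h(z)=(1+|z|^2)^{-(d+\alpha)/2}.
\end{align}

Let $\Lambda=\{1,\dots,\ell\}^d$ and
\begin{align}
D_\Lambda(x,y)=
\begin{cases}
D(x-y)&[\text{free boundary condition}],\\
\sum_{z\in\Zd}D(x-y+\ell z)\quad&[\text{periodic boundary condition}].
\end{cases}
\end{align}
We write $\dist$ for the Euclidean distance in the first case and for the
torus distance in the second. In both cases, uniformly in $\ell$,
\begin{align}\label{eq:Dbd}
D_\Lambda(x,y)\asymp\dist(x,y)^{-d-\alpha}\quad[x\ne y],\qquad
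\sum_{y\in\Lambda}D_\Lambda(x,y)\le1.
\end{align}

\subsubsection{The Edwards--Anderson model}
A bond is a two-element subset $e=\{x,y\}$ of $\Lambda$. Let
$D_e=D_\Lambda(x,y)$ and $\varphi_e=\varphi_x\varphi_y$, and let $\xi_e$ be
independent copies of $\xi$. The Hamiltonian is
\begin{align}
H_\Lambda(\varphi)=-\sum_e\sqrt{D_e}\,\xi_e\,\varphi_e
\qquad[\varphi\in\{\pm1\}^\Lambda].
\end{align}
We denote by $\Exp{\cdot}$ the average over independent samples from the
probability measure proportional to $e^{-\beta H_\Lambda}$, and we define
$G_{\beta,\Lambda}$ and $q_x$ by \eqref{eq:Gintro}. The overlap in
$B\subset\Lambda$ and the order parameter are
\begin{align}
R_B=\frac1{|B|}\sum_{x\in B}q_x,\qquad
\theta_{\beta,\Lambda}=\E\Exp{|R_\Lambda|}.
\end{align}
Since $\E\Exp{R_B^2}=|B|^{-2}\sum_{x,y\in B}G_{\beta,\Lambda}(x,y)$, the
average of the two-point function over $\Lambda\times\Lambda$ lies between
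$\theta_{\beta,\Lambda}^2$ and $\theta_{\beta,\Lambda}$.

At high temperature the two-point function is dominated by a random-walk
Green function. Results of this kind go back to \cite{fz87}, and we include a
short proof only for completeness.

\begin{proposition}\label{prop:high}
Let $\zeta=5\beta^2\,\E[\xi^2e^{4\beta|\xi|}]$ and $p=\zeta e^\zeta$. If
$p<1$, then
\begin{align}
G_{\beta,\Lambda}(x,y)\le\sum_{n=0}^\infty p^nD_\Lambda^n(x,y),\qquad
\theta_{\beta,\Lambda}^2\le\frac1{(1-p)|\Lambda|},
\end{align}
where $D_\Lambda^n$ is the $n$th power of the matrix $D_\Lambda$.
\end{proposition}

\subsubsection{Gibbs measures in a Gaussian field}
Let $\Omega$ be a finite set, let $\nu:\Omega\to(0,\infty)$, and let
$v:\Omega\to\R^n$ satisfy $|v(\omega)|\le1$ for all $\omega$. Define
\begin{align}\label{eq:w}
w(\omega|y)=\frac{\nu(\omega)\,e^{y\cdot v(\omega)}}
{\sum_{\omega'\in\Omega}\nu(\omega')\,e^{y\cdot v(\omega')}}
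\qquad[y\in\R^n].
\end{align}
We write $a_\pm=\max\{\pm a,0\}$. The following positivity principle is the
main tool of this paper.

\begin{theorem}\label{thm:pos}
Let $T\ge2$ and let $Y$ be a centered Gaussian vector in $\R^n$ with
covariance $T\,\mathrm{Id}$. Given $Y$, let $\omega_0,\omega_1$ be independent
samples from $w(\cdot|Y)$. Then
\begin{align}\label{eq:pos}
\E\big[\big(v(\omega_0)\cdot v(\omega_1)\big)_-\big]
\le\frac{C}{(\log T)^{1/34}},
\end{align}
where $C$ is a universal constant, independent of $n,\Omega,\nu$ and $v$.
\end{theorem}

\subsubsection{The main results}
\begin{theorem}\label{thm:main}
Let $d\ge1$ and suppose that Assumption~\ref{ass} holds with $0<\alpha<d$.
There are $C,\beta_0<\infty$, depending only on $D$ and $\E|\xi|^3$, such
that, for all $\beta\ge\beta_0$, all $\ell\ge\beta^{2/d}$ and either boundary
condition,
\begin{align}\label{eq:main}
\theta_{\beta,\Lambda}\ge1-\frac{C}{(\log\beta)^{1/68}}.
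\end{align}
Under the periodic boundary condition, we also have
\begin{align}\label{eq:pointwise}
G_{\beta,\Lambda}(x,y)\ge1-\frac{2C}{(\log\beta)^{1/68}}
\qquad[x,y\in\Lambda].
\end{align}
\end{theorem}

If $\xi$ has an exponential moment, Proposition~\ref{prop:high} applies for
small $\beta$, so the model undergoes a phase transition.

For spread-out models we can reach the SK critical point, which is $\beta=1$
in our normalization. Let $\varrho_\beta$ be the second moment of the Parisi
measure of the SK model in zero field. It is positive for $\beta>1$ (see
Proposition~\ref{prop:SK}).

\begin{theorem}\label{thm:spread}
Let $0<\alpha<d$, let $D$ be given by \eqref{eq:eg}, let $\xi$ be Gaussian,
and impose the periodic boundary condition. Then, for every $\beta>1$,
\begin{align}
\liminf_{L\to\infty}\,\inf_{\ell\ge L}\theta_{\beta,\Lambda}
\ge\varrho_\beta>0.
\end{align}
\end{theorem}

These bounds imply two other customary formulations of spin-glass order.
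Regard the periodic Gibbs measure as a random probability measure on
$\{\pm1\}^{\Zd}$, by periodic extension of the spins. Let $\Gamma$ be any
subsequential limit in distribution as $\ell\to\infty$, and let $\mathcal T$
be the tail $\sigma$-field of the spins. By symmetry, $\Gamma[\varphi_o]=0$.

\begin{corollary}\label{cor}
Let $\theta_\beta=\liminf_{\ell\to\infty}\theta_{\beta,\Lambda}$ under the
periodic boundary condition. (It is positive for large $\beta$ in
Theorem~\ref{thm:main}, and for large $L$ in Theorem~\ref{thm:spread}.) Then
the Edwards--Anderson order parameter satisfies
\begin{align}\label{eq:qEA}
\E\,\Gamma\big[\Gamma[\varphi_o|\mathcal T]^2\big]\ge\theta_\beta^2,
\end{align}
and the free energy of two coupled copies has a cusp at zero coupling:
\begin{align}\label{eq:cusp}
\liminf_{\ell\to\infty}\frac1{|\Lambda|}
\E\log\Exp{e^{\epsilon\sum_xq_x}}\ge\theta_\beta|\epsilon|
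\qquad[\epsilon\in\R].
\end{align}
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}
\item
In view of \cite{coe87}, the range of $\alpha$ is optimal for $d=1$, except
possibly for the marginal value $\alpha=1$. We do not treat $\alpha\ge d$ or
the nearest-neighbor model. We also do not show that the transition point is
unique, or decide between the droplet and replica-symmetry-breaking
descriptions of the ordered phase.
\item
Theorem~\ref{thm:pos} applies to mean-field models as well. For the pure
$p$-spin model with $p$ odd and $N$ spins, take
$v(\varphi)=N^{-p/2}\varphi^{\otimes p}$ and $T=\beta^2N$. It follows that the
overlap of the unperturbed model is asymptotically nonnegative at every
$\beta>0$.
\item
The exponents $1/34$ and $1/68$ have not been optimized.
\end{enumerate}
\end{remark}

\section{Analysis for the underlying Gaussian field}
Section~\ref{ss:pos} introduces the random walk in \eqref{eq:recintro} and
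derives Theorem~\ref{thm:pos} from two lemmas, one on $\varPi$ and one on the
remainder of the iteration. The lemmas are proven in
Sections~\ref{ss:Pi}--\ref{ss:rem}. In this section, $C$ and the constants in
$O(\cdot)$ are universal.

We need two classical inequalities. Let $\gamma$ be a Gaussian measure on
$\R^n$ with covariance $\tau\,\mathrm{Id}$ and arbitrary mean. Let $A$ be a
smooth Lipschitz function such that $e^A\gamma$ is a probability measure. The
logarithmic Sobolev inequality \cite{g75} states that
\begin{align}\label{eq:LSI}
\int A\,e^A\,\mathrm d\gamma\le\frac\tau2\int|\nabla A|^2e^A\,\mathrm d\gamma.
\end{align}
If $A$ is also concave, the Brascamp--Lieb inequality \cite{bl76} states that
\begin{align}\label{eq:BL}
\mathrm{Var}_{e^A\gamma}(a\cdot x)\le\tau|a|^2\qquad[a\in\R^n].
\end{align}

\subsection{Proof of Theorem~\ref{thm:pos}}\label{ss:pos}
It is enough to prove that, for every integer $M\ge2$,
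\begin{align}\label{eq:goal}
T\ge M^{8(M^{16}+1)}\quad\Longrightarrow\quad
\E\big[\big(v(\omega_0)\cdot v(\omega_1)\big)_-\big]\le CM^{-1/2}.
\end{align}
Indeed, for large $T$ we take $M=\lfloor(\frac1{16}\log T)^{1/17}\rfloor$,
and for bounded $T$ we use that the left-hand side of \eqref{eq:pos} is at
most 1.

\paragraph{\it The amount of disorder to be resampled.}
Let $W$ be a standard Brownian motion in $\R^n$ and let $Y_t=W_{T-t}$ for
$t\in[0,T]$. Given $W$, sample $\omega_0,\omega_1$ independently from
$w(\cdot|Y_0)$. With $g$ a standard Gaussian vector, define
\begin{align}
w_t(\omega|y)=\E\big[w(\omega|y+\sqrt t\,g)\big],\qquad
\varPi_t(\omega,y)=\nabla_y\log w_t(\omega|y).
\end{align}
Thus $w_t(\cdot|Y_t)$ is the conditional law of $\omega_0$ given $Y_t$. By
\eqref{eq:w},
\begin{align}\label{eq:Pi0}
\varPi_0(\omega,y)=v(\omega)-\sum_{\omega'}w(\omega'|y)\,v(\omega').
\end{align}
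Hence $|\varPi_0|\le2$, and $\E|\varPi_0(\omega_0,Y_0)|^2\le1$ because it is
the mean of a conditional variance of $v$. Differentiating $w_t$ under the
expectation, and then using the Markov property of $W$, we get
\begin{align}\label{eq:mart}
\varPi_t(\omega_0,Y_t)
=\E\big[\varPi_0(\omega_0,Y_0)\,\big|\,\omega_0,Y_t\big]
=\E\big[\varPi_0(\omega_0,Y_0)\,\big|\,\omega_0,(Y_{t'})_{t'\ge t}\big].
\end{align}
Therefore $|\varPi_t|\le2$, and $\varPi_t(\omega_0,Y_t)$ is a martingale as
$t$ decreases. Its $M^{16}$ increments between the times $M^{8i}$,
$1\le i\le M^{16}+1$, are orthogonal, and their second moments add up to at
most 1. So there are deterministic times $s<t\le T$ such that
\begin{align}\label{eq:st}
s\ge M^8,\qquad t=M^8s,\qquad
\E\big|\varPi_s(\omega_0,Y_s)-\varPi_t(\omega_0,Y_t)\big|^2\le M^{-16}.
\end{align}
We fix these $s$ and $t$ for the rest of the section.

\paragraph{\it The random walk.}
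Given $Y_s=y$, define
\begin{align}
\cD(\omega,\omega')=
\frac{\E[w(\omega|y+\sqrt s\,g)\,w(\omega'|y+\sqrt s\,g)]}{w_s(\omega|y)},
\qquad\varPi(\omega)=\varPi_s(\omega,y).
\end{align}
We suppress the dependence of $\cD$ and $\varPi$ on $Y_s$. The matrix $\cD$
is stochastic and reversible with respect to $w_s(\cdot|y)$. Its spectrum
lies in $[0,1]$, since
\begin{align}
\sum_\omega w_s(\omega|y)f(\omega)\,\cD f(\omega)
=\E\bigg[\Big(\sum_\omega w(\omega|y+\sqrt s\,g)f(\omega)\Big)^2\bigg]\ge0.
\end{align}
Also, $\cD(\omega_0,\cdot)$ is the conditional law of $\omega_1$ given
$(\omega_0,Y_s,Y_t)$. Using independent randomness, we run the walk $\cD$
forward from $\omega_1$ and backward from $\omega_0$. This gives a sequence
$(\omega_j)_{j\in\Z}$ which, conditionally on $(Y_s,Y_t)$, is a stationary
reversible Markov chain with transition matrix $\cD$.

By \eqref{eq:Pi0}--\eqref{eq:mart}, we have
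$\varPi(\omega_0)=v(\omega_0)-\E[v(\omega_1)|\omega_0,Y_s]$. This is the
equation $v=\varPi+\cD v$. After $N$ iterations,
\begin{align}\label{eq:iter}
v=\sum_{i=0}^{N-1}\cD^i\varPi+\cD^Nv.
\end{align}
The next two lemmas control the two terms on the right.

\begin{lemma}\label{lem:Pi}
For every $j\ge0$,
\begin{align}
\E\big[\big(\varPi(\omega_0)\cdot\varPi(\omega_j)\big)_-\big]\le CM^{-8}.
\end{align}
\end{lemma}

\begin{lemma}\label{lem:rem}
For every $N\ge1$ and $j\ge0$,
\begin{align}
\E\big|\cD^Nv(\omega_0)-\cD^Nv(\omega_j)\big|^2&\le\frac jN,\label{eq:slow}\\
\E\big[\big(\varPi(\omega_0)\cdot\cD^Nv(\omega_0)\big)^2\big]
&\le\frac2{\sqrt s}+\frac6{\sqrt N}.\label{eq:orth}
\end{align}
\end{lemma}

\paragraph{\it Replacing the first $\varPi$ by $v$.}
Let $N=M^6$ and $0\le j\le2M$. By \eqref{eq:iter} and the Markov property,
\begin{align}
\varPi(\omega_0)\cdot v(\omega_j)
&=\sum_{i=0}^{N-1}\E\big[\varPi(\omega_0)\cdot\varPi(\omega_{j+i})
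\,\big|\,\omega_0,\omega_j,Y_s\big]+\varPi(\omega_0)\cdot\cD^Nv(\omega_0)
\nonumber\\
&\quad+\varPi(\omega_0)\cdot\big(\cD^Nv(\omega_j)-\cD^Nv(\omega_0)\big).
\end{align}
The function $a\mapsto a_-$ is convex and subadditive. We apply Jensen's
inequality and Lemma~\ref{lem:Pi} to the sum, \eqref{eq:orth} to the second
term and \eqref{eq:slow} to the third. This gives
\begin{align}\label{eq:half}
\E\big[\big(\varPi(\omega_0)\cdot v(\omega_j)\big)_-\big]
\le CNM^{-8}+\sqrt{8M^{-3}}+2\sqrt{2M/N}\le CM^{-3/2}.
\end{align}

\paragraph{\it Replacing the second $\varPi$ by $v$.}
Now let $\bar v=\cD^Mv$. Using \eqref{eq:iter} with $N=M$, first at
$\omega_0$ and then at $\omega_1$, we obtain
\begin{align}\label{eq:final}
v(\omega_0)\cdot v(\omega_1)
&=\sum_{i=0}^{M-1}\cD^i\varPi(\omega_0)\cdot v(\omega_1)
+\big(\bar v(\omega_0)-\bar v(\omega_1)\big)\cdot v(\omega_1)\nonumber\\
&\quad+\sum_{i=0}^{M-1}\cD^i\varPi(\omega_1)\cdot\bar v(\omega_1)
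+|\bar v(\omega_1)|^2.
\end{align}
By reversibility and the conditional independence of past and future,
\begin{align}
\cD^i\varPi(\omega_0)\cdot v(\omega_1)
&=\E\big[\varPi(\omega_{-i})\cdot v(\omega_1)\,\big|\,
\omega_0,\omega_1,Y_s\big],\\
\cD^i\varPi(\omega_1)\cdot\bar v(\omega_1)
&=\E\big[\varPi(\omega_{1-i})\cdot v(\omega_{1+M})\,\big|\,\omega_1,Y_s\big].
\end{align}
The time differences here are at most $2M$. By stationarity and
\eqref{eq:half}, the negative part of each of the $2M$ summands in
\eqref{eq:final} has expectation $O(M^{-3/2})$. The second term in
\eqref{eq:final} has $L^1$ norm at most $M^{-1/2}$ by \eqref{eq:slow}, and
the last term is nonnegative. This proves \eqref{eq:goal}, and hence
Theorem~\ref{thm:pos}, subject to Lemmas~\ref{lem:Pi}--\ref{lem:rem}.\qed

\subsection{Proof of Lemma~\ref{lem:Pi}}\label{ss:Pi}
The case $j=0$ is trivial, so let $j\ge1$. Set
\begin{align}
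\tau=t-s,\qquad X=Y_s-Y_t,\qquad u_i=\varPi_t(\omega_i,Y_t)\quad[i=0,j].
\end{align}
Let $\gamma_a$ be the Gaussian density with mean $\tau a$ and covariance
$\tau\,\mathrm{Id}$, so that
$\gamma_a(x)=\gamma_0(x)e^{a\cdot x-\tau|a|^2/2}$. The vector $X$ is
independent of $Y_t$ and has density $\gamma_0$. The idea is that, by
\eqref{eq:st}, observing $\omega_i$ essentially shifts $X$ by $\tau u_i$, and
two shifts with a negative inner product are too unlikely to occur together.

We introduce
\begin{align}
A_i&=\log\frac{w_s(\omega_i|Y_t+X)}{w_t(\omega_i|Y_t)}-u_i\cdot X
+\frac\tau2|u_i|^2\qquad[i=0,j],\\
I&=\log\frac{\cD^j(\omega_0,\omega_j)}{w_s(\omega_j|Y_s)},\\
K&=A_0+A_j+I+\tau\,u_0\cdot u_j.\label{eq:K}
\end{align}
Each of these is the logarithm of the ratio of a true density to another
probability density:
\begin{itemize}
\item
Given $(Y_t,\omega_i)$, the density of $X$ is $e^{A_i}\gamma_{u_i}(X)$, by
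Bayes' formula.
\item
Given $Y_s$, the law of $(\omega_0,\omega_j)$ is
$e^Iw_s(\omega_0|Y_s)\,w_s(\omega_j|Y_s)$.
\item
Given $Y_t$, the density of $(\omega_0,\omega_j,X)$ is
\begin{align}
e^Iw_s(\omega_0|Y_s)\,w_s(\omega_j|Y_s)\,\gamma_0(X)
=e^Kw_t(\omega_0|Y_t)\,w_t(\omega_j|Y_t)\,\gamma_{u_0+u_j}(X).
\end{align}
\end{itemize}
Consequently, each $Z\in\{A_0,A_j,I,K\}$ satisfies $\E e^{-Z}=1$. Since
$Z_-\le e^{-Z}$, it follows that $\E Z_-\le1$ and $\E Z_+\le\E Z+1$. By
\eqref{eq:K},
\begin{align}\label{eq:entropy}
\tau\,\E[(u_0\cdot u_j)_-]\le\E\big[K_-+(A_0)_++(A_j)_++I_+\big]
\le4+\E A_0+\E A_j+\E I.
\end{align}

The gradient of $A_i$ with respect to $X$ is $\varPi(\omega_i)-u_i$. Also,
$(\omega_j,Y_s,Y_t)$ has the same law as $(\omega_0,Y_s,Y_t)$. Applying
\eqref{eq:LSI} conditionally on $(Y_t,\omega_i)$, and then \eqref{eq:st}, we
obtain
\begin{align}\label{eq:Abd}
\E A_i\le\frac\tau2\,\E|\varPi(\omega_i)-u_i|^2\le\frac\tau2M^{-16}.
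\end{align}

Next, $\E I$ is the mutual information of $\omega_0$ and $\omega_j$
conditionally on $Y_s$. By construction, $\omega_0$ and $\omega_j$ are
independent given $(Y_s,Y_0)$. By the data-processing inequality, $\E I$ is
therefore at most the mutual information of $\omega_0$ and $Y_0$
conditionally on $Y_s$. Applying \eqref{eq:LSI} to the law of $Y_0$ given
$(Y_s,\omega_0)$, we get
\begin{align}\label{eq:Ibd}
\E I\le\E\log\frac{w(\omega_0|Y_0)}{w_s(\omega_0|Y_s)}
\le\frac s2\,\E|\varPi_0(\omega_0,Y_0)|^2\le\frac s2.
\end{align}

Since $\tau=(M^8-1)s$, \eqref{eq:entropy}--\eqref{eq:Ibd} yield
$\E[(u_0\cdot u_j)_-]\le CM^{-8}$. Finally, $|\varPi|$ and $|u_i|$ are at
most 2, so \eqref{eq:st} implies
\begin{align}
\E\big|\varPi(\omega_0)\cdot\varPi(\omega_j)-u_0\cdot u_j\big|
\le4\,\E|\varPi(\omega_0)-u_0|\le4M^{-8}.
\end{align}
The lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:rem}}\label{ss:rem}
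Let $\rho_i=\cD^Nv(\omega_i)$ and $f_i=\varPi(\omega_i)\cdot\rho_i$, so that
$|\rho_i|\le1$ and $|f_i|\le2$. With $(\cdot,\cdot)$ the inner product of
$\R^n$-valued functions under $w_s(\cdot|Y_s)$, the spectral theorem gives
\begin{align}
\E\big[|\rho_0-\rho_j|^2\,\big|\,Y_s\big]=2\big(v,\cD^{2N}(1-\cD^j)v\big)
\le2j\max_{0\le z\le1}z^{2N}(1-z)\le\frac jN.
\end{align}
This is \eqref{eq:slow}.

For \eqref{eq:orth}, we first show that $f_0$ and $f_1$ are close. Let
$V=(Y_0-Y_s)/s$. For $i\in\{0,1\}$, the density of $Y_0-Y_s$ given
$(Y_s,\omega_i)$ is proportional to $e^{-|x|^2/(2s)}w(\omega_i|Y_s+x)$.
Integration by parts and \eqref{eq:mart} show that
$\E[V|Y_s,\omega_i]=\varPi(\omega_i)$. The function $\log w(\omega_i|\cdot)$
is concave, and $\rho_i$ is determined by $(Y_s,\omega_i)$. Hence, by
\eqref{eq:BL},
\begin{align}\label{eq:V}
\E|V\cdot\rho_i-f_i|\le s^{-1/2}\qquad[i=0,1].
\end{align}
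Given $(Y_s,\omega_0,\omega_1)$, the density of $Y_0-Y_s$ is proportional to
$e^{-|x|^2/(2s)}w(\omega_0|Y_s+x)\,w(\omega_1|Y_s+x)$. Another integration by
parts gives
\begin{align}
\bar V\equiv\E[V|Y_s,\omega_0,\omega_1]
=\E\big[\varPi_0(\omega_0,Y_0)+\varPi_0(\omega_1,Y_0)\,\big|\,
Y_s,\omega_0,\omega_1\big],
\end{align}
so $|\bar V|\le4$. By Jensen's inequality, \eqref{eq:V} remains valid with
$\bar V$ in place of $V$. Therefore
\begin{align}\label{eq:f01}
\E|f_0-f_1|\le2s^{-1/2}+\E|\bar V\cdot(\rho_0-\rho_1)|
\le2s^{-1/2}+4N^{-1/2}.
\end{align}

Now we use $\varPi=v-\cD v$, and then exchange $\omega_0$ and $\omega_1$:
\begin{align}
\E f_0^2&=\E\big[f_0\,\rho_0\cdot\big(v(\omega_0)-v(\omega_1)\big)\big]
=\E\big[(f_0\rho_0-f_1\rho_1)\cdot v(\omega_0)\big]\nonumber\\
&\le\E|f_0-f_1|+2\,\E|\rho_0-\rho_1|.
\end{align}
Together with \eqref{eq:slow} and \eqref{eq:f01}, this proves
\eqref{eq:orth}.\qed

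\section{Analysis for the two-point function}
We now return to the spin glass. Section~\ref{ss:facts} collects the results
that we quote. In Section~\ref{ss:main} we prove Theorem~\ref{thm:main} by
induction on scales, using a bound on misaligned blocks
(Lemma~\ref{lem:align}) and a bound at the initial scale
(Lemma~\ref{lem:init}). These two lemmas are proven in
Sections~\ref{ss:align}--\ref{ss:init}. Section~\ref{ss:spread} treats the
spread-out model, and Section~\ref{ss:rest} contains the remaining proofs.
From now on, $c$ and $C$ may depend on $D$ and $\E|\xi|^3$, but not on
$\beta$, $\ell$ or the scale.

\subsection{List of known facts}\label{ss:facts}
The first proposition follows from Taylor's theorem. Its use for replacing
couplings by Gaussian ones is taken from \cite{ch06,c06}.

\begin{proposition}\label{prop:taylor}
Let $\xi$ be as in Assumption~\ref{ass} and let $g$ be a standard Gaussian
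variable. If $F$ is bounded and has three bounded continuous derivatives,
then
\begin{align}
|\E F(\xi)-\E F(g)|&\le\tfrac16(\E|\xi|^3+\E|g|^3)\,\|F'''\|_\infty,
\label{eq:lind}\\
|\E[\xi F(\xi)]-\E F'(\xi)|&\le\tfrac32\,\E|\xi|^3\,\|F''\|_\infty.
\label{eq:ibp}
\end{align}
\end{proposition}

The next one combines symmetrization with the maximal inequality for
sub-Gaussian variables.

\begin{proposition}[e.g., \cite{blm13}]\label{prop:max}
Let $(X_e)_{e\in E}$ be finitely many independent centered random variables,
and let $\varnothing\ne S\subset\{\pm1\}^E$. Then
\begin{align}
\E\max_{\eta\in S}\sum_{e\in E}\eta_eX_e
\le2\Big(2\log|S|\sum_{e\in E}\E X_e^2\Big)^{1/2}.
\end{align}
\end{proposition}

The last two propositions are needed only for Theorem~\ref{thm:spread}.

\begin{proposition}[Gaussian interpolation; e.g., \cite{gt02,p13}]
\label{prop:comp}
Let $H_1,H_2$ be centered Gaussian processes on a finite set, with
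covariances $C_1,C_2$ that agree on the diagonal. If $C_1\le C_2+\delta$
everywhere, then
\begin{align}
\E\log\sum_\varphi e^{-\beta H_1(\varphi)}
\ge\E\log\sum_\varphi e^{-\beta H_2(\varphi)}-\frac{\beta^2\delta}2.
\end{align}
\end{proposition}

\begin{proposition}[\cite{gt02,t06,p08,to02}]\label{prop:SK}
Let $F^{\rm SK}_N(\beta)=\frac1N\E\log\sum_\varphi e^{-\beta H(\varphi)}$,
where $H$ is the centered Gaussian process on $\{\pm1\}^N$ with covariance
$\frac1{2N}(\varphi^1\cdot\varphi^2)^2$. Then $F^{\rm SK}_N$ converges
pointwise on $(0,\infty)$ to a differentiable function $F^{\rm SK}$, whose
derivative is $\frac\beta2(1-\varrho_\beta)$. Moreover, $\varrho_\beta>0$ for
$\beta>1$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:main}
Let
\begin{align}\label{eq:b}
b=\frac{\min\{\alpha,d-\alpha\}}{10},\qquad\kappa=\frac b{d+\alpha},
\end{align}
and note that $\kappa d\ge b/2$. For an integer $r\ge2$, an \emph{$r$-box} is
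a product of integer intervals, each with at least $r$ and fewer than $2r$
points. Two $r$-boxes are \emph{close} if they are disjoint and lie in a
common cube of side $4r^{1+\kappa}$. Define
\begin{align}
\delta(r)=\max\big\{\E\Exp{(R_BR_{B'})_-}:
B,B'\subset\Lambda\text{ are close $r$-boxes}\big\},
\end{align}
with $\delta(r)=0$ if there is no such pair.

Let $2\le r_0\le\ell$ be an integer, let
$r_{j+1}=\lceil r_j^{1+\kappa}\rceil$, and let $J$ be the first index with
$r_J>\ell$. An integer interval with at least $r$ points can be cut into
intervals with at least $r$ and fewer than $2r$ points. Starting from
$\cB_J=\{\Lambda\}$, we can therefore construct successively finer partitions
$\cB_{J-1},\dots,\cB_0$ of $\Lambda$, where $\cB_j$ consists of $r_j$-boxes.
Any two distinct members of $\cB_j$ inside the same member of $\cB_{j+1}$ are
close. Set
\begin{align}
a_j=\sum_{B\in\cB_j}\frac{|B|}{|\Lambda|}\,\E\Exp{|R_B|},\qquad
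\text{so that }a_J=\theta_{\beta,\Lambda}.
\end{align}

If $X,X'$ are independent copies of a bounded real random variable under an
expectation $\mathsf E$, then
$\mathsf E(XX')_-=2\,\mathsf EX_+\,\mathsf EX_-$, and hence
\begin{align}
\mathsf E|X|-|\mathsf EX|=2\min\{\mathsf EX_+,\mathsf EX_-\}
\le\sqrt{2\,\mathsf E(XX')_-}.
\end{align}
Fix the spins and $A\in\cB_{j+1}$. We take $X=R_B$, where $B\subset A$ is
chosen from $\cB_j$ with probability $|B|/|A|$. Then $\mathsf EX=R_A$, and
\begin{align}
\sum_{B\subset A}\frac{|B|}{|A|}|R_B|-|R_A|
\le\bigg(2\sum_{B,B'\subset A}\frac{|B||B'|}{|A|^2}(R_BR_{B'})_-\bigg)^{1/2}.
\end{align}
The terms with $B=B'$ vanish. Taking $\E\Exp{\cdot}$, using Jensen's
inequality and averaging over $A$, we obtain
$a_j-a_{j+1}\le\sqrt{2\delta(r_j)}$. Therefore
\begin{align}\label{eq:scales}
\theta_{\beta,\Lambda}\ge a_0-\sum_{j=0}^{J-1}\sqrt{2\delta(r_j)}.
\end{align}

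We choose $r_0=\lceil\beta^{2/d}\rceil$. At this scale a typical single bond
is already weak, while the bonds of a box are still strong collectively. The
following two lemmas make use of these two facts.

\begin{lemma}\label{lem:align}
If $\beta$ is large enough, then $\delta(r)\le C(\log r)^{-1/34}$ for all
integers $r\ge\beta^{2/d}$.
\end{lemma}

\begin{lemma}\label{lem:init}
If $\beta$ is large enough and $r=\lceil\beta^{2/d}\rceil$, then
$\E\Exp{R_B^2}\ge1-Cr^{-b/2}$ for every $r$-box $B\subset\Lambda$.
\end{lemma}

We have $|R_B|\ge R_B^2$ and $\log r_j\ge(1+\kappa)^j\log r_0$. Inserting the
lemmas into \eqref{eq:scales} thus gives
\begin{align}
\theta_{\beta,\Lambda}\ge1-Cr_0^{-b/2}
-\frac C{(\log r_0)^{1/68}}\sum_{j=0}^\infty(1+\kappa)^{-j/68},
\end{align}
which implies \eqref{eq:main}.

For \eqref{eq:pointwise}, let $\eta=1$ if $R_\Lambda\ge0$ and $\eta=-1$
otherwise. Under the periodic boundary condition, translation invariance
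gives $\E\Exp{\eta q_x}=\theta_{\beta,\Lambda}$ for every $x$. Since
$1-q_xq_y\le(1-\eta q_x)+(1-\eta q_y)$, we conclude that
$1-G_{\beta,\Lambda}(x,y)\le2(1-\theta_{\beta,\Lambda})$.\qed

\subsection{Bound on misaligned blocks}\label{ss:align}
Here we prove Lemma~\ref{lem:align}. For a nonempty set $E$ of bonds, let
\begin{align}
Q_E=\frac1{|E|}\sum_{\{x,y\}\in E}q_xq_y,\qquad
\text{and write }\beta_e=\beta\sqrt{D_e}.
\end{align}
If $B,B'$ are disjoint and $E$ consists of all bonds between them, then
$Q_E=R_BR_{B'}$.

Suppose first that, for every $e\in E$, the variable $\xi_e$ is Gaussian and
$\beta_e^2\ge a$, where $a|E|\ge2$. The other couplings may have any law. We
claim that
\begin{align}\label{eq:gauss}
\E\Exp{(Q_E)_-}\le C\big(\log(a|E|)\big)^{-1/34}.
\end{align}
To see this, write $\beta_e\xi_e=\sqrt a\,g_e+\sqrt{\beta_e^2-a}\,g_e'$ for
$e\in E$, with independent standard Gaussian variables $g_e,g_e'$. Condition
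on all the disorder except $(g_e)_{e\in E}$. The Gibbs measure is then of the
form \eqref{eq:w}, with
\begin{align}
\Omega=\{\pm1\}^\Lambda,\qquad
v(\varphi)=|E|^{-1/2}(\varphi_e)_{e\in E},\qquad
Y=\sqrt{a|E|}\,(g_e)_{e\in E}.
\end{align}
Since $v(\varphi^1)\cdot v(\varphi^2)=Q_E$, Theorem~\ref{thm:pos} with
$T=a|E|$ gives \eqref{eq:gauss}.

For general $\xi$, we make a random sample of the couplings Gaussian. Let
$B,B'$ be close $r$-boxes, and let $\cP$ be the set of bonds $\{x,y\}$ with
$x\in B$, $y\in B'$ and $\dist(x,y)\ge r^{1-\kappa}$. The proportion of bonds
between $B$ and $B'$ that are not in $\cP$ is at most $Cr^{-\kappa d}$. Hence,
for large $r$,
\begin{align}\label{eq:P}
|\cP|\ge\tfrac12r^{2d},\qquad|Q_\cP-R_BR_{B'}|\le Cr^{-b/2}.
\end{align}
Let $\lambda=\beta^2r^{-d-\alpha}$. Since $1\le\beta^2\le r^d$, we have
$r^{-d-\alpha}\le\lambda\le r^{-\alpha}$. By \eqref{eq:Dbd} and \eqref{eq:b},
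\begin{align}\label{eq:betae}
c\lambda r^{-b}\le\beta_e^2\le C\lambda r^b\qquad[e\in\cP].
\end{align}
Let $n=\lceil r^{2b}/\lambda\rceil$. Then, for large $r$,
\begin{align}
r^{2b}\le n\le2r^{d+\alpha+2b}\le2r^{2d-8b}\le|\cP|.
\end{align}
This is the step where $\alpha<d$ is essential. Let $E$ be a uniformly chosen
$n$-element subset of $\cP$, independent of everything else. For fixed spins,
$Q_E$ has mean $Q_\cP$ and variance at most $1/n$. Together with
\eqref{eq:P}, this implies
\begin{align}\label{eq:sample}
\E\Exp{(R_BR_{B'})_-}\le\max_{E\subset\cP:\,|E|=n}\E\Exp{(Q_E)_-}+Cr^{-b/2}.
\end{align}

Fix such a set $E$. The third derivative of $\Exp{(Q_E)_-}$ with respect to
$\xi_e$ equals $\beta_e^3$ times the joint cumulant of $(Q_E)_-$ and three
copies of $\varphi_e^1+\varphi_e^2$. It is therefore bounded by $C\beta_e^3$.
We replace $\xi_e$, $e\in E$, by Gaussian variables one at a time. By
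\eqref{eq:lind} and \eqref{eq:betae}, this changes $\E\Exp{(Q_E)_-}$ by at
most
\begin{align}
Cn(\lambda r^b)^{3/2}\le C\lambda^{1/2}r^{7b/2}
\le Cr^{(7b-\alpha)/2}\le Cr^{-3b/2}.
\end{align}
After the replacement, \eqref{eq:gauss} applies with $a=c\lambda r^{-b}$, for
which $an\ge cr^b$. So the right-hand side of \eqref{eq:sample} is at most
$C(\log r)^{-1/34}$.\qed

\subsection{Bound at the initial scale}\label{ss:init}
Here we prove Lemma~\ref{lem:init}. For $r=\lceil\beta^{2/d}\rceil$ we have
$\beta^2r^{-d-\alpha}\asymp r^{-\alpha}$. Let $\cP$ now be the set of bonds
$\{x,y\}\subset B$ with $\dist(x,y)\ge r^{1-\kappa}$. Then
\begin{align}\label{eq:betae0}
cr^{-\alpha}\le\beta_e^2\le Cr^{-\alpha+b}\qquad[e\in\cP],
\end{align}
and
\begin{align}\label{eq:init1}
1-\E\Exp{R_B^2}\le Cr^{-\kappa d}
+\frac2{|B|^2}\sum_{e\in\cP}\big(1-\E[\Exp{\varphi_e}^2]\big).
\end{align}
As a function of $\xi_e$, the correlation $F=\Exp{\varphi_e}$ satisfies
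$F'=\beta_e(1-F^2)$ and $|F''|\le\beta_e^2$. By \eqref{eq:ibp},
\begin{align}
1-\E[\Exp{\varphi_e}^2]\le\frac1{\beta_e}\E\big[\xi_e\Exp{\varphi_e}\big]
+C\beta_e.
\end{align}
By Proposition~\ref{prop:max} and \eqref{eq:betae0},
\begin{align}\label{eq:init2}
\sum_{e\in\cP}\frac1{\beta_e}\E\big[\xi_e\Exp{\varphi_e}\big]
\le\E\max_{\varphi\in\{\pm1\}^B}\sum_{e\in\cP}\frac{\xi_e}{\beta_e}\varphi_e
\le C|B|^{3/2}r^{\alpha/2}.
\end{align}
Combining \eqref{eq:betae0}--\eqref{eq:init2} with $|B|\ge r^d$, we arrive at
\begin{align}
1-\E\Exp{R_B^2}\le C\big(r^{-\kappa d}+r^{-(d-\alpha)/2}
+r^{-(\alpha-b)/2}\big)\le Cr^{-b/2}.
\end{align}
This proves Lemma~\ref{lem:init}, and with it Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:spread}}\label{ss:spread}
In this subsection, constants depend only on $d$ and $\alpha$. We use
\eqref{eq:scales} with $r_0=\lceil L^{3/4}\rceil$ and $\ell\ge L$.

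By \eqref{eq:eg}, $D_\Lambda(x,y)\ge c\min\{L^{-d},|x-y|^{-d-\alpha}\}$. Let
$r\ge r_0$, so that $L\le r^{4/3}$, and let $E$ be the set of all bonds
between two close $r$-boxes. Since $\beta>1$,
\begin{align}
|E|\min_{e\in E}\beta_e^2\ge cr^{2d}\min\{r^{-4d/3},r^{-d-\alpha-b}\}
\ge cr^b.
\end{align}
For large $L$, \eqref{eq:gauss} therefore gives
$\delta(r)\le C(\log r)^{-1/34}$, and \eqref{eq:scales} becomes
\begin{align}\label{eq:spread1}
\theta_{\beta,\Lambda}\ge a_0-C(\log L)^{-1/68}.
\end{align}

It remains to bound $a_0$ from below. This is a statement about the Kac
limit, and we follow the comparison arguments of \cite{gt03,ft04}. Let
$(\cdot,\cdot)$ be the standard inner product on $\R^\Lambda$. We claim that,
for every $q\in\{\pm1\}^\Lambda$,
\begin{align}\label{eq:sandwich}
|\Lambda|R_\Lambda^2\le(q,D_\Lambda q)
\le\sum_{B\in\cB_0}|B|R_B^2+C|\Lambda|L^{-1/4}.
\end{align}
The function $h$ is a mixture of Gaussian functions, so it is positive
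definite. Hence the symmetric stochastic matrix $D_\Lambda$ has its spectrum
in $[0,1]$, and the constant function is an eigenvector with eigenvalue 1.
This gives the lower bound. For the upper bound, let $P$ be the orthogonal
projection onto the functions that are constant on each $B\in\cB_0$. Since
$|\nabla h|\le Ch$, we have $\sum_y|D(x-y)-D(x'-y)|\le C|x-x'|/L$. It follows
that $\|(1-P)D_\Lambda f\|_\infty\le CL^{-1/4}$ whenever $\|f\|_\infty\le1$.
Taking $f=q$ and $f=Pq$, we obtain
\begin{align}
(q,D_\Lambda q)&=(Pq,D_\Lambda Pq)+\big(q,(1-P)D_\Lambda q\big)
+\big(q,(1-P)D_\Lambda Pq\big)\nonumber\\
&\le(Pq,Pq)+C|\Lambda|L^{-1/4},
\end{align}
which is the upper bound in \eqref{eq:sandwich}.

Let $F_\Lambda(\beta)=|\Lambda|^{-1}\E\log\sum_\varphi
e^{-\beta H_\Lambda(\varphi)}$. It is unchanged if we add to $H_\Lambda$ an
independent centered Gaussian constant of variance
$\frac12\sum_xD_\Lambda(x,x)$. The covariance of the Hamiltonian then becomes
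$\frac12(q,D_\Lambda q)$, which equals $\frac12|\Lambda|$ on the diagonal. By
\eqref{eq:sandwich} and Proposition~\ref{prop:comp}, for every $\beta>0$,
\begin{align}
\sum_{B\in\cB_0}\frac{|B|}{|\Lambda|}F^{\rm SK}_{|B|}(\beta)
-C\beta^2L^{-1/4}\le F_\Lambda(\beta)\le F^{\rm SK}_{|\Lambda|}(\beta).
\end{align}
Thus $F_\Lambda\to F^{\rm SK}$ pointwise, along any sequence with
$L\to\infty$ and $\ell\ge L$. These functions are convex and the limit is
differentiable, so the derivatives converge too. Gaussian integration by
parts gives
\begin{align}
F_\Lambda'(\beta)=\frac\beta2
\bigg(1-\frac{\E\Exp{(q,D_\Lambda q)}}{|\Lambda|}\bigg).
\end{align}
By Proposition~\ref{prop:SK}, we conclude that
$|\Lambda|^{-1}\E\Exp{(q,D_\Lambda q)}\to\varrho_\beta$. The upper bound in
\eqref{eq:sandwich} and $|R_B|\ge R_B^2$ now imply
$\liminf a_0\ge\varrho_\beta$. In view of \eqref{eq:spread1}, the theorem
follows.\qed

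\subsection{Proofs of Corollary~\ref{cor} and Proposition~\ref{prop:high}}
\label{ss:rest}
\paragraph{\it Proof of Corollary~\ref{cor}.}
Let $G(x)=\E[\Gamma[\varphi_o\varphi_x]^2]$. It is the limit of the periodic
two-point functions along the chosen subsequence. For a fixed cube $B$, the
overlap $R_\Lambda$ is the average of $R_{B+z}$ over all translations $z$ of
the torus. Hence
$\E\Exp{R_B^2}\ge\E\Exp{R_\Lambda^2}\ge\theta_{\beta,\Lambda}^2$, and in the
limit $|B|^{-2}\sum_{x,y\in B}G(x-y)\ge\theta_\beta^2$. Letting $B$ grow, we
obtain $\limsup_{|x|\to\infty}G(x)\ge\theta_\beta^2$.

Let $\mathcal F_k$ be generated by $\{\varphi_x:|x|\ge k\}$. For $|x|\ge k$,
the Schwarz inequality gives
\begin{align}
\Gamma[\varphi_o\varphi_x]^2
=\Gamma\big[\Gamma[\varphi_o|\mathcal F_k]\,\varphi_x\big]^2
\le\Gamma\big[\Gamma[\varphi_o|\mathcal F_k]^2\big].
\end{align}
The expectation of the right-hand side is therefore at least $\theta_\beta^2$
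for every $k$. Backward martingale convergence yields \eqref{eq:qEA}.

Flipping all the spins of one sample reverses the sign of $R_\Lambda$. By
this symmetry and Jensen's inequality,
\begin{align}
\Exp{e^{\epsilon|\Lambda|R_\Lambda}}
\ge\tfrac12\Exp{e^{|\epsilon||\Lambda||R_\Lambda|}}
\ge\tfrac12e^{|\epsilon||\Lambda|\Exp{|R_\Lambda|}},
\end{align}
which implies \eqref{eq:cusp}.\qed

\paragraph{\it Proof of Proposition~\ref{prop:high}.}
For a set $E$ of bonds, let $G_E$ be the two-point function of the model in
which only the bonds of $E$ are present. Let $\bar G(x,y)=\max_EG_E(x,y)$.
Fix $x\ne y$, and add to $E$ a new bond $e=\{x,z\}$ with weight
$e^{\tau\varphi_e}$. As functions of $\tau$, the correlations
$u_1=\Exp{\varphi_x\varphi_y}$, $u_2=\Exp{\varphi_z\varphi_y}$ and
$u_3=\Exp{\varphi_x\varphi_z}$ satisfy
\begin{align}
u_1'=u_2-u_1u_3,\qquad u_2'=u_1-u_2u_3,\qquad u_3'=1-u_3^2.
\end{align}
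With $U=u_1^2+u_2^2$, it follows that $|U'|\le4U$ and
\begin{align}
(u_1^2)''=2u_2^2-8u_1u_2u_3+6u_1^2u_3^2\le10\,U\le10\,e^{4|\tau|}U(0).
\end{align}
We expand $u_1^2$ around $\tau=0$ and put $\tau=\beta\sqrt{D_e}\,\xi_e$. The
linear term has mean zero, and $D_e\le1$, so
\begin{align}
G_{E\cup\{e\}}(x,y)\le(1+\zeta D_e)\,G_E(x,y)+\zeta D_e\,\bar G(z,y).
\end{align}
If no bond of $E$ contains $x$, then $G_E(x,y)=0$. Adding the bonds at $x$
one at a time, and using $\sum_zD_\Lambda(x,z)\le1$, we obtain
\begin{align}
\bar G(x,y)\le\delta_{x,y}+p\sum_zD_\Lambda(x,z)\,\bar G(z,y).
\end{align}
Since $p<1$ and $\bar G\le1$, iteration gives the bound on
$G_{\beta,\Lambda}$. Summing that bound over $x$ and $y$ gives the bound on
$\theta_{\beta,\Lambda}$.\qed

\end{document}
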